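\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Disjoint anisotropic minimal graphs]{Meeks's conjecture for anisotropic minimal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many disjoint domains in $\R^n$ can support anisotropic minimal graphs with zero boundary values. The number is finite for every elliptic integrand. It equals two, as in Meeks's conjecture, for all integrands that are $C^2$ close to area. It can be arbitrarily large for integrands that are $C^{1,\alpha}$ close to area. These results hold for all $n \geq 2$.
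\end{abstract}
\maketitle

\section{Introduction}

Meeks conjectured that at most two disjoint domains can support minimal graphs with zero boundary values. In this paper we decide whether this is true for anisotropic minimal graphs. In every dimension $n \geq 2$ it is false in general, and it is true in a $C^2$ neighborhood of the area functional.

To be precise, let $\Phi$ be a smooth, positive, one-homogeneous function on $\R^{n+1} \setminus \{0\}$. We assume that for some $\lambda \in (0,1]$, the ellipticity constant,
$$\lambda|\xi|^2 \leq D^2\Phi(\nu)(\xi,\xi) \leq \lambda^{-1}|\xi|^2 \quad \text{whenever } \nu \in \mathbb{S}^n,\ \xi \perp \nu.$$
We say that an open set $\Omega \subset \R^n$ \emph{supports a graph} if there is a function $u \in C^\infty(\Omega) \cap C(\overline\Omega)$, not identically zero, such that $u = 0$ on $\partial\Omega$ and the graph $\Sigma$ of $u$ is a critical point of
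$$\int_\Sigma \Phi(\nu)\,d\mathcal{H}^n.$$
Here $\nu$ is the upward unit normal. Nothing is assumed about the growth of $u$ or the regularity of $\partial \Omega$. Let $N(\Phi)$ be the largest number of pairwise disjoint open sets that support graphs. Linear functions on two complementary half-spaces show that $N(\Phi) \geq 2$.

\begin{thm}\label{main}
Let $n \geq 2$.
\begin{enumerate}[(a)]
\item For every $\Phi$ we have $N(\Phi) \leq C(n,\lambda)$.
\item There is $\eta(n) > 0$ such that $N(\Phi) = 2$ whenever $\|\Phi - 1\|_{C^2(\mathbb{S}^n)} < \eta$.
\end{enumerate}
\end{thm}

The dependence on $\lambda$ in (a) cannot be removed, and the $C^2$ norm in (b) cannot be replaced by any $C^{1,\alpha}$ norm with $\alpha<1$:

\begin{thm}\label{examples}
Let $n \geq 2$ and $N \geq 3$. There are even integrands $\Phi_k$ with a common ellipticity constant such that $N(\Phi_k) \geq N$ and $\Phi_k \to 1$ in $C^{1,\alpha}(\mathbb{S}^n)$ for all $\alpha < 1$. The graphs in these examples are Lipschitz.
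\end{thm}

For the area functional the problem has a long history (see \cite{MP}). Meeks and Rosenberg \cite{MR} proved finiteness under a gradient bound in their work on the helicoid. Li and Wang \cite{LW} obtained the unconditional bound $(n+1)2^{n+1}$, and Tkachev \cite{T} improved it to $e(n+1)^2$, and to three when $n = 2$. The conjecture was verified under growth or curvature hypotheses by Spruck \cite{Sp} and Zhou \cite{Z} in the plane, and by Benedetti and Nelli \cite{BN} for $n \leq 6$. A proof of the planar conjecture appears in the recent preprint \cite{P1}; see also \cite{P2} and \cite{We}. Area is a special case of Theorem \ref{main}, but our concern is the anisotropic problem, which to our knowledge has not been treated before. In that setting the coordinate functions are not harmonic and there is no monotonicity formula \cite{A2}. A perturbative result in the same topology as (b), for the Bernstein problem, is proved in \cite{CL}.

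The proof of (b) is built on an idea of Du, Mooney, Yang and Zhu \cite{DMYZ}, who extended the half-space Bernstein theorem of Edelen and Wang \cite{EW} to anisotropic graphs. They show by a barrier argument of Krylov type that the extremal slope of a graph over a half-space is attained in every blow-down, and then use the minimizing property of graphs to finish. Here there is no flat boundary from which to measure slopes. We measure one graph against another instead, using their hyperbolic distance in the upper half-space, and we show that this distance is attained in every blow-down (Lemma \ref{Trapping}). The underlying two-point computation is in the tradition of \cite{IL} and \cite{B}. Related conformal changes are used to prove intersection theorems in \cite{I} and \cite{NZ}. Graphs with small slope are handled by the Alt--Caffarelli--Friedman inequality \cite{ACF}.

The examples exploit the fact that graphs whose slopes have different sizes can solve different constant-coefficient equations. That the Alt--Caffarelli--Friedman exponent drops for two different operators was shown by Soave and Terracini \cite{ST}. As in \cite{M}, we choose the solutions first and the integrand afterwards.

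\vspace{3mm}

Section \ref{Prelim} contains energy estimates, a description of the limits of subgraphs, and the two-point inequality. Theorem \ref{main} is proved in Section \ref{Proof}, and Theorem \ref{examples} in Section \ref{Ex}.

\section{Preliminaries}\label{Prelim}

We write points of $\R^{n+1}$ as $X = (x,s)$ and $Y = (y,t)$. We set $e = e_{n+1}$, $\HH = \{s > 0\}$ and $\proj(x,s) = x$. Balls in $\R^n$ are denoted by $B_r$, and balls in $\R^{n+1}$ by $\mathbf{B}_r(X)$.

\subsection{Anisotropic Minimal Graphs}
With $\phi(p) = \Phi(-p,1)$, the Euler--Lagrange equation is
\begin{equation}\label{EL}
\operatorname{div} b(\nabla u) = 0, \qquad b(p) := \nabla\phi(p) - \nabla\phi(0).
\end{equation}
The function $-u$ solves the equation for $\Phi(-z,z_{n+1})$, which has the same ellipticity constant and the same distance to $1$ as $\Phi$. We may therefore pass to positive or negative parts and extend by zero. From now on a \emph{solution} is a continuous function $u \geq 0$ on $\R^n$, $u \not\equiv 0$, that is smooth and solves (\ref{EL}) in $\Omega = \{u > 0\}$. Different solutions are allowed to have different integrands.

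We measure the size of a solution by
$$m(R) := R^{-n-2}\int_{B_R} \min\{u,R\}^2.$$
Replacing $u$ by $R^{-1}u(R\,\cdot)$ replaces $m$ by $m(R\,\cdot)$. Clearly
\begin{equation}\label{Trivial}
m(R) \leq |B_1|, \qquad m(R') \geq (R/R')^{n+2}m(R) \quad \text{for } R' \geq R.
\end{equation}

Let $\gamma(p) = \min\{|p|^2,|p|\}$. Ellipticity gives $|b(p)| \leq C\min\{|p|,1\}$ and $b(p)\cdot p \geq c\gamma(p)$, with constants depending on $\lambda$. In particular $|b|^2 \leq C\,b\cdot p$. Put $v = \min\{u,1\}$, test (\ref{EL}) with $(v-\sigma)_+\zeta^2$ for a cutoff $\zeta$, and let $\sigma \to 0$. On $\{u<1\}$ we use the Cauchy--Schwarz inequality, and on $\{u \geq 1\}$ we use that $b$ is bounded and $v = v^2$. Since $|\nabla (v^2)| \leq 2v^2 + 2\gamma(\nabla v)$, the result is that $v \in W^{1,1}_{loc}(\R^n)$ and
\begin{equation}\label{Cacc}
\int_{B_R} \gamma(\nabla v) + |\nabla (v^2)| \leq C(n,\lambda)\int_{B_{R+1}} v^2.
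\end{equation}
Applying the H\"older and Sobolev inequalities to $v^2$ in $B_1$ and rescaling, we get
\begin{equation}\label{Thin}
m(R) \leq C(n,\lambda)\left(R^{-n}|\Omega \cap B_R|\right)^{1/n} m(2R).
\end{equation}

\subsection{Small Solutions}

\begin{lem}\label{Small}
Let $u_j$ be solutions whose integrands tend to $1$ in $C^2(\mathbb{S}^n)$. Assume that $0 < m_j(1) \to 0$ and that $m_j(R)/m_j(1)$ is bounded in $j$ for each $R$. Then a subsequence of $m_j(1)^{-1/2}\min\{u_j,1\}$ converges in $L^2_{loc}(\R^n)$ to a subharmonic function $w \geq 0$, and
$$\int_{B_1}w^2 = 1, \qquad R^{-n-2}\int_{B_R} w^2 \leq \liminf_{j} \frac{m_j(R)}{m_j(1)} \quad \text{for } R \geq 1.$$
\end{lem}
\begin{proof}
Let $\epsilon_j^2 = m_j(1)$ and $v_j = \min\{u_j,1\}$. By (\ref{Cacc}), $v_j^2/\epsilon_j^2$ is bounded in $W^{1,1}_{loc}$. A subsequence converges in $L^1_{loc}$, so $v_j/\epsilon_j$ converges in $L^2_{loc}$. Only subharmonicity remains to be checked.

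Let $0 \leq \zeta \in C_c^\infty(\R^n)$. Testing (\ref{EL}) with $\zeta\min\{(u_j-\sigma)_+/\sigma,1\}$ and letting $\sigma \to 0$ gives $\int_{\Omega_j} b_j(\nabla u_j)\cdot\nabla\zeta \leq 0$. On the support of $\zeta$ we have
$$|\{u_j \geq 1\}| + \int \gamma(\nabla v_j) \leq C\epsilon_j^2, \qquad \int |\nabla v_j| \leq C\epsilon_j.$$
For each $\delta > 0$ and all large $j$ we also have $|b_j(p) - p| \leq \delta|p| + C_\delta\gamma(p)$. Hence $\epsilon_j^{-1}\int \nabla v_j\cdot\nabla\zeta \leq C\delta + C_\delta\epsilon_j$. It follows that $\int w\Delta\zeta \geq 0$.
\end{proof}

Let $w \geq 0$ be subharmonic on $\R^n$, and set $J(r) = \int_{B_r}|\nabla w|^2|x|^{2-n}$. Let $\mu(r) \in [0,1]$ be the fraction of $\partial B_r$ on which $w > 0$. We will use the inequalities
\begin{equation}\label{ACF}
\frac{J(r)}{r^2} \leq Cr^{-n-2}\int_{B_{2r}}w^2, \qquad r\frac{d}{dr}\,\frac{J(r)}{r^2} \geq (2 - 4\mu(r))\frac{J(r)}{r^2} \quad \text{for a.e. } r.
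\end{equation}
Indeed, the computation in \cite{ACF} gives the first inequality and $rJ' \geq 2\alpha J$, where $\alpha \geq 0$ and $\alpha(\alpha+n-2)$ is the first Dirichlet eigenvalue of a spherical cap of fraction $\mu(r)$. It rests on integrating $\Delta(w^2) \geq 2|\nabla w|^2$ against $|x|^{2-n}$, and does not require $w$ to be continuous (see \cite{V}). The Friedland--Hayman inequality \cite{FH} gives $\alpha \geq 2(1-\mu)$.

\subsection{Minimizing Properties and Limits}
For a solution $u$ let $E = \{0 < s \leq u(x)\}$, and let $\Sigma = \partial E \cap \HH$ be its graph. The field $\nabla\Phi(\nu)$, extended to be independent of $s$, is divergence-free in $\Omega \times \R$. Hence, for Lipschitz functions $\zeta \geq 0$ with compact support in $\HH$,
\begin{equation}\label{Calib}
\int_\Sigma \zeta\,\Phi(\nu) \leq \max_{\mathbb{S}^n}|\nabla\Phi| \int_E |D\zeta|.
\end{equation}
This is the minimizing property of graphs used in \cite{DMYZ}. When $\Phi$ is $C^1$ close to $1$ it gives $\mathcal{H}^n(\Sigma \cap \mathbf{B}_r) \leq 4\mathcal{H}^n(E \cap \partial\mathbf{B}_r)$ for almost all $r$, provided $\mathbf{B}_r \subset \HH$. By the isoperimetric inequality it follows that $|E \cap \mathbf{B}_r(X)| \geq c_0(n)r^{n+1}$ for $X \in E$.

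A \emph{phase} in an open set $U \subset \R^{n+1}$ is a relatively closed set $F \subset U$, together with a stationary integral $n$-varifold $V$ in $U$, such that:
\begin{enumerate}[(P1)]
\item $|F \cap \mathbf{B}_r(X)| \geq c_0r^{n+1}$ whenever $X \in F$ and $\mathbf{B}_r(X) \subset U$;
\item $\partial F \cap U \subset \spt V$;
\item $\int \zeta\,d\|V\| \leq \int_F |D\zeta|$ for all Lipschitz $\zeta \geq 0$ with compact support in $U$.
\end{enumerate}
Property (P3) implies that $\spt V \subset F$ and that $\|V\|(\mathbf{B}_r) \leq Cr^n$ locally. Convergence of phases means that the sets converge in $L^1_{loc}$ and locally in Hausdorff distance, and that the varifolds converge. We call $F \subset \HH$ \emph{downward closed} if $(x,s) \in F$ implies $\{x\} \times (0,s] \subset F$. We call two phases \emph{non-overlapping} if $|F_1 \cap F_2| = 0$. Both properties pass to limits.

\begin{lem}\label{Compact}
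Let $u_j$ be solutions whose integrands tend to $1$ in $C^2(\mathbb{S}^n)$. Then a subsequence of $(E_j,\Sigma_j)$ converges to a downward closed phase in $\HH$, possibly empty. Likewise, any sequence of phases in $\HH$, or in open sets increasing to $\R^{n+1}$, has a subsequence that converges to a phase.
\end{lem}
\begin{proof}
The areas of $\Sigma_j$ are locally bounded by (\ref{Calib}). Let $A_j$ be the second fundamental form and $a_j = D^2\Phi_j(\nu)|_{T\Sigma_j}$. Graphs are stable, so
$$\int_{\Sigma_j} \tr(a_jA_j^2)\zeta^2 \leq \int_{\Sigma_j} a_j(\nabla\zeta,\nabla\zeta)$$
for compactly supported $\zeta$ (see \cite{ChL} for the second variation). Thus $A_j$ is locally bounded in $L^2$. Since $\tr(a_jA_j) = 0$ and $a_j \to I$ uniformly, the mean curvature tends to zero locally in $L^2$. By Allard's compactness theorem \cite{A1}, a subsequence of $\Sigma_j$ converges to a stationary integral varifold $V$.

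We may assume that $E_j$ converges in $L^1_{loc}$. Let $F$ be the support of Lebesgue measure restricted to the limit. The volume bound for $E_j$ gives Hausdorff convergence to $F$ and (P1), and it shows that $F$ agrees almost everywhere with the $L^1_{loc}$ limit. Near a point outside $\spt V$ the perimeter of $E_j$ tends to zero, so $F$ is full or empty there. This is (P2), and (P3) follows from (\ref{Calib}). The proof for phases is the same, since by (P2) the perimeter of $F_j$ is bounded by $\|V_j\|$.
\end{proof}

We also note that if $F_j \to F$ in $L^1_{loc}(\HH)$ and $F$ is downward closed, then
\begin{equation}\label{Shadow}
|(B_R \cap \proj F) \setminus \proj F_j| \to 0 \quad \text{for each } R.
\end{equation}
Indeed, if $(x,\sigma) \in F$ and $x \notin \proj F_j$, then $\{x\}\times(\sigma/2,\sigma) \subset F \setminus F_j$, and $\sigma>0$ is arbitrary.

We call $X \in F$ \emph{regular} if, near $X$, $V$ is a smooth minimal hypersurface with multiplicity one and $F$ is the closed region on one side of it.

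\begin{lem}\label{Regular}
If some blow-up of a phase $F$ at $X \in F$ lies in a half-space bounded by a hyperplane $P$ through the origin, then $X$ is regular.
\end{lem}
\begin{proof}
The blow-up $(F',V')$ is a phase with $0 \in \partial F'$. So $V'$ is a nonzero stationary cone in a half-space, and it is therefore $P$ with some integer multiplicity $q \geq 1$ (see \cite{S}). By (P1) and (P2), $F'$ is the half-space. Apply (P3) to $(1 - \operatorname{dist}(\cdot,P))_+$ times a very wide cutoff in the directions of $P$. This gives $q = 1$. By Allard's theorem \cite{A1}, $V$ is smooth with multiplicity one near $X$. Finally, $F$ occupies exactly one side of it because $F'$ does.
\end{proof}

The next lemma uses the following maximum principle of Wickramasekera \cite[Theorem 19.1]{W}, which sharpens a theorem of Ilmanen \cite{I}. \emph{If the supports of two stationary integral $n$-varifolds in an open subset of $\R^{n+1}$ meet in a set of zero $\mathcal{H}^{n-1}$ measure, then they are disjoint.}

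\begin{lem}\label{Contact}
Let $F_1, F_2$ be non-overlapping, downward closed phases in $\HH$, and let $\Gamma = F_1 \cap F_2$. Then $\Gamma$ lies in the interior of $F_1 \cup F_2$, and $\Gamma$ is a union of vertical rays $\{x\} \times (0,\infty)$.
\end{lem}
\begin{proof}
Let $S_i = \spt V_i$. By (P1) and (P2), $\Gamma = S_1 \cap S_2$. Let $\Gamma_0$ be the set of points of $\Gamma$ that are regular for both phases, and let $Z = \Gamma \setminus \Gamma_0$. By the classical strong maximum principle, $S_1 = S_2$ near each point of $\Gamma_0$, and $F_1 \cup F_2$ is a neighborhood of that point. In particular $Z$ is closed in $\HH$.

We claim that $\mathcal{H}^{n-1}(Z) = 0$. By Almgren's stratification (see \cite{Wh}), at all $X \in \Gamma$ outside a set of dimension at most $n-2$, some tangent cone of $V_1+V_2$ is invariant along an $(n-1)$-dimensional subspace. It suffices to show that such $X$ are in $\Gamma_0$. The corresponding blow-ups $F_1', F_2'$ are non-overlapping products of that subspace with nonempty finite unions of planar sectors.

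Consider a maximal sector of $F_2'$, with opening $2\theta$ and bisector $e'$, and suppose that $\theta < \pi/2$. We apply (P3) to the function $(1 - X\cdot e')_+$, multiplied by three cutoffs:
\begin{itemize}
\item an angular cutoff that equals one on this sector and zero on the other sectors of $F_2'$;
\item a cutoff that removes a thin tube around the axis;
\item a very wide cutoff along the axis.
\end{itemize}
The first has zero gradient almost everywhere in $F_2'$, and the other two contribute errors that vanish in the limit. Both faces of the sector lie in $\spt V_2'$. We obtain $1/\cos\theta \leq \tan\theta$, which is false. Hence $F_2'$ contains a half-space, and $F_1'$ lies in the complementary one. The same holds with the indices exchanged, so $X \in \Gamma_0$ by Lemma \ref{Regular}. This proves the claim.

Let $W$ be the multiplicity one varifold of $\Gamma_0$. It is stationary in $\HH \setminus Z$. Since $\mathcal{H}^{n-1}(Z) = 0$ and $\|W\|(\mathbf{B}_r) \leq Cr^n$, a cutoff argument shows that it is stationary in $\HH$. Then $V_1 - W$ is a stationary integral varifold whose support meets $S_2$ only in $Z$. By the maximum principle above it does not meet $S_2$ at all. The same holds for $V_2 - W$ and $S_1$. Thus $S_1 = S_2 = \Gamma$ in a small ball around any point of $\Gamma$. In that ball the boundary of $F_1 \cup F_2$ is contained in $Z$, which does not disconnect the ball. So $F_1 \cup F_2$ contains the ball.

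Finally, let $X \in \Gamma$ and let $h > 0$ be small. Almost every point of $F_2 + he$ lies outside $F_1$, because $F_1$ is downward closed and $|F_1 \cap F_2| = 0$. Near $X + he$ such points must lie in $F_2$. By (P1) we get $X + he \in F_2$, and in the same way $X + he \in F_1$. Since $\Gamma$ is closed and downward closed, it contains the whole ray through $X$.
\end{proof}

\subsection{Two-Point Inequality}
For a smooth function $f > 0$ and distinct points $X, Y \in \HH$, set
$$Q_f(X,Y) = \frac{f(X)\,st}{d^2}, \qquad d = |X-Y|, \qquad \tau = \frac{X-Y}{d}.$$
The gradients of $\log Q_f$ in $X$ and in $Y$ are
$$N_1 = N_0 + \frac{Df}{f}, \qquad N_2 = \frac{e}{t} + \frac{2\tau}{d}, \qquad \text{where } N_0 = \frac{e}{s} - \frac{2\tau}{d}.$$
If $\mathcal{R}$ is the reflection in $\tau^\perp$, then direct calculation gives
$$\mathcal{R}N_2 = \frac{s}{t}N_0, \qquad \rho^2 := d^2|N_0|^2 = \frac{d^2 + 4st}{s^2} \geq 1.$$
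We will always assume that
\begin{equation}\label{Slow}
d\,|Df(X)| \leq f(X)/4.
\end{equation}
Then $N_1 \neq 0$, and the angle $\theta$ between $N_0$ and $N_1$ satisfies $\sin\theta \leq d|Df|/f$ and $\cos\theta > 0$. Below, $\nabla$ and $\Delta$ are the gradient and Laplacian on the hypersurface through $X$.

\begin{lem}\label{TwoPoint}
Let $S_1, S_2 \subset \HH$ be smooth minimal hypersurfaces. Assume that $Q_f$ has a local maximum on $S_1 \times S_2$ at $(X,Y)$, and that (\ref{Slow}) holds. Then at $X$ we have
\begin{equation}\label{Key}
Lf := \Delta f + \frac{2}{s}\nabla s\cdot\nabla f \leq \beta\,\frac{|\nabla f|^2}{f}, \qquad \beta := \frac{4}{(1+\cos\theta)\rho^2} \leq 4.
\end{equation}
If $f$ is constant, then the second fundamental forms of $S_1$ at $X$ and of $S_2$ at $Y$ vanish.
\end{lem}
\begin{proof}
The tangent planes are $N_1^\perp$ and $N_2^\perp = \mathcal{R}(N_0^\perp)$. Let $v_1,\dots,v_n$ be an orthonormal basis of $N_1^\perp$. Let $v_i' \in N_0^\perp$ be its image under the rotation by $\theta$ that takes the direction of $N_1$ to that of $N_0$. Then $\sum|v_i - v_i'|^2 = 2(1-\cos\theta)$.

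Fix $i$, drop it from the notation, and put $g = sf$, $a = v\cdot\tau$ and $a' = v'\cdot\tau$. For $\xi = v - \mathcal{R}v'$ we have $\xi\cdot\tau = a+a'$ and $|\xi|^2 = |v-v'|^2 + 4aa'$. So the Euclidean Hessian of $\log Q_f$ in the direction $(v,\mathcal{R}v')$ is
$$\frac{D^2g(v,v)}{g} - \frac{(Dg\cdot v)^2}{g^2} - \frac{(\mathcal{R}v'\cdot e)^2}{t^2} + \frac{4a^2 + 4a'^2 - 2|v-v'|^2}{d^2}.$$
Orthogonality to $N_1$ and $N_2$ gives $Dg\cdot v/g = 2a/d$ and $\mathcal{R}v'\cdot e/t = 2a'/d$. The expression thus reduces to $D^2g(v,v)/g - 2|v-v'|^2/d^2$.

The Hessian on $S_1\times S_2$ is nonpositive. It contains in addition the terms $N_1\cdot A_1(v,v)$ and $N_2\cdot A_2(\mathcal{R}v',\mathcal{R}v')$, where $A_1, A_2$ are the vector second fundamental forms. These terms sum to zero over $i$ by minimality. Therefore
$$\frac{Lf}{f} = \frac{\Delta g}{g} \leq \frac{4(1-\cos\theta)}{d^2} = \frac{4\sin^2\theta}{(1+\cos\theta)d^2}.$$
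The component of $N_0$ tangent to $S_1$ is $-\nabla f/f$. Hence $\sin\theta = d|\nabla f|/(\rho f)$, and (\ref{Key}) follows.

If $f$ is constant then $v_i' = v_i$, and the sum above is zero. Each $(v_i,\mathcal{R}v_i)$ is then in the kernel of the Hessian on $S_1 \times S_2$. Pairing $(v,\mathcal{R}v)$ with $(v,0)$ gives
$$0 = N_1\cdot A_1(v,v) + (-4a^2 - 4a^2 + 8a^2)/d^2.$$
The basis was arbitrary, so $A_1 = 0$ at $X$. By symmetry $A_2 = 0$ at $Y$.
\end{proof}

\begin{lem}\label{Tilt}
Let $F_1,F_2$ be downward closed phases in $\HH$. Assume that $Q_f$ has a local maximum on $F_1 \times F_2$ at $(X,Y)$, and that (\ref{Slow}) holds. Then $X$ and $Y$ are regular, with outer normals in the directions $N_1$ and $N_2$. Moreover, $N_1 \cdot e \geq 0$, $N_2\cdot e \geq 0$, and
$$|x-y| \geq d/2, \qquad |\nabla s|(X) \geq 1/(2\rho).$$
\end{lem}
\begin{proof}
Regularity follows from Lemma \ref{Regular}, since $N_1$ and $N_2$ are nonzero. Lowering $X$ or $Y$ cannot increase $Q_f$, so $N_1\cdot e$ and $N_2\cdot e$ are nonnegative. By (\ref{Slow}) this gives
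$$s^2 - t^2 \leq |x-y|^2 + sd/4, \qquad t^2 - s^2 \leq |x-y|^2.$$
Whatever the sign of $s - t$, it follows that $(s-t)^2 \leq |x-y|^2 + d^2/4$. Thus $|x-y| \geq d/2$. The horizontal part of $N_1$ now has length at least $3/(4d)$, while $|N_1| \leq 5\rho/(4d)$. The ratio of these two lengths is $|\nabla s|$.
\end{proof}

\section{Proof}\label{Proof}

In the next two lemmas $F_1$ and $F_2$ are nonempty, non-overlapping, downward closed phases in $\HH$. We define
$$\kappa := \inf\left\{\frac{|X-Y|}{\sqrt{st}} : X \in F_1,\ Y \in F_2\right\} \in [0,\infty).$$
This equals $2\sinh(\delta/2)$, where $\delta$ is the hyperbolic distance between $F_1$ and $F_2$. Let $R_k \to \infty$. After passing to a subsequence, $R_k^{-1}F_i$ converges to a phase $F_i'$. We have $|X-Y|^2 \geq \kappa^2st$ on $F_1' \times F_2'$, and we call $(X,Y) \in F_1'\times F_2'$ an \emph{extremal pair} if equality holds.

Our first lemma is a two-surface counterpart of \cite[Lemma 3.1]{DMYZ}.

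\begin{lem}\label{Trapping}
There is $h(n,\kappa) > 0$ such that for every $r > 0$ there is an extremal pair with $s = rh$ and $|x| \leq 2r$.
\end{lem}
\begin{proof}
If $F_1 \cap F_2 \neq \emptyset$, then $\kappa = 0$, and by Lemma \ref{Contact} both $F_i'$ contain the ray $\{0\}\times(0,\infty)$. So we may assume that $F_1 \cap F_2 = \emptyset$. Replacing $R_k$ by $rR_k$, we may also assume that $r = 1$.

If $d^2 \leq (\kappa^2+1)st$, then $t/s$ and $\rho$ are bounded above in terms of $\kappa$. Fix $c_1(\kappa) > 0$ such that $1/(2\rho) \geq c_1$ for all such pairs, and fix $A \geq 1$ with $c_1(Ac_1 - 3) > n$. Let
$$h = 1/A, \qquad \psi = 1 + As - |x|^2, \qquad D = \{\psi > 0,\ 0 < s \leq h\}.$$
In $D$ we have $\psi \leq 2$ and $|x|^2 \leq 2$. On a minimal hypersurface, at points of $D$ where $|\nabla s| \geq c_1$,
\begin{equation}\label{Barrier}
L\psi \geq -2n + \frac{2}{s}|\nabla s|\left(A|\nabla s| - 3\right) > 0.
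\end{equation}

Suppose that the lemma fails for this $h$. By Hausdorff convergence there is $\epsilon_0 \in (0,1)$ such that, for large $k$,
\begin{equation}\label{Top}
d^2 \geq (\kappa^2+\epsilon_0)st \quad \text{if } X \in R_k^{-1}F_1,\ s = h,\ |x| \leq 2,\ Y \in R_k^{-1}F_2.
\end{equation}
Let $f = \kappa^2 + \epsilon\psi^4$ with $16\epsilon \leq \epsilon_0$. We claim that if $\epsilon$ is small, independently of $k$, then
\begin{equation}\label{Claim}
Q_f \leq 1 \quad \text{on } (D \cap R_k^{-1}F_1) \times R_k^{-1}F_2.
\end{equation}

It is enough to prove this for the lowered phases $(R_k^{-1}F_i - \sigma e)\cap\HH$, and then let $\sigma \to 0$. These phases are contained in $R_k^{-1}F_i$, and their closures in $\R^{n+1}$ are disjoint. So $Q_f$ is continuous up to $\partial\HH$. It vanishes where $s = 0$ or $t = 0$, and it tends to zero as $|Y| \to \infty$. It is at most $1$ where $\psi = 0$ by the definition of $\kappa$, and where $s = h$ by (\ref{Top}). If the claim fails, $Q_f$ therefore has a maximum larger than $1$ at a pair $(X,Y)$ with $X$ in the interior of $D$.

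At this pair $d^2 < fst \leq (\kappa^2+1)st$. Since $f \geq \epsilon\psi^4$,
$$\frac{d\,|Df|}{f} \leq 4\sqrt{\epsilon}\,\psi|D\psi|\sqrt{st} \leq C(n,\kappa)\sqrt\epsilon.$$
Thus (\ref{Slow}) holds for small $\epsilon$, and Lemma \ref{Tilt} gives $|\nabla s| \geq c_1$. By (\ref{Barrier}) and (\ref{Key}),
$$12\epsilon\psi^2|\nabla\psi|^2 < Lf \leq 16\,\frac{\beta\epsilon\psi^4}{f}\,\epsilon\psi^2|\nabla\psi|^2.$$
This is a contradiction once $\beta\epsilon\psi^4/f \leq 3/4$. If $\kappa > 0$, the latter holds for small $\epsilon$ because $\beta \leq 4$. If $\kappa = 0$, then $d^2 < 16\epsilon st$. In that case $t/s \to 1$, $\rho \to 2$ and $\theta \to 0$ uniformly as $\epsilon \to 0$, so $\beta \to 1/2$. This proves (\ref{Claim}).

Now fix any $X \in F_1$ and $Y \in F_2$. For large $k$ the point $R_k^{-1}X$ lies in $D \cap \{\psi \geq 3/4\}$. By (\ref{Claim}) and scale invariance, $|X-Y|^2 \geq (\kappa^2 + \epsilon/4)st$. This contradicts the definition of $\kappa$.
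\end{proof}

\begin{lem}\label{Filling}
Let $G = \proj(F_1 \cup F_2)$. Along the subsequence chosen above, there is $\delta > 0$ such that $|B_{\delta R_k} \setminus G| = o(R_k^n)$.
\end{lem}
\begin{proof}
By (\ref{Shadow}) it suffices to show that $\proj(F_1' \cup F_2')$ contains almost all of some ball $B_\delta$.

Assume first that $\kappa = 0$. By Lemma \ref{Trapping}, $F_1' \cap F_2'$ contains points arbitrarily close to the origin. By Lemma \ref{Contact} it contains the vertical rays through these points. Being closed, it contains $e$. Applying Lemma \ref{Contact} again, $F_1' \cup F_2'$ is a neighborhood of $e$, and we are done.

Assume now that $\kappa > 0$. Define the continuous function
$$q(X) = \min_{Y \in F_2'}\frac{|X-Y|^2}{st},$$
and let $\Gamma_1 = F_1' \cap \{q = \kappa^2\}$. This set is closed in $\HH$. By Lemmas \ref{Tilt} and \ref{TwoPoint}, it consists of regular points at which the second fundamental form vanishes.

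We claim that $\Gamma_1$ is relatively open in $\partial F_1'$. Work on the smooth hypersurface $\partial F_1'$ near a point of $\Gamma_1$. Suppose that a function $f>0$ with small gradient touches $q$ from below at $X$, and let $Y$ realize $q(X)$. The set $\{Y' : |X-Y'|^2 < q(X)st'\}$ is a ball that misses $F_2'$ and has $Y$ on its boundary. So $Y$ is regular by Lemma \ref{Regular}. Extending $f$ to be constant in the normal direction, we get $Lf \leq 4|\nabla f|^2/f$ at $X$ from Lemma \ref{TwoPoint}. Hopf's proof of the strong maximum principle uses only test functions of the form $\text{const} + \epsilon\varphi$, with $L\varphi > 0$ and $\epsilon$ small, and these violate the inequality. Hence $q \equiv \kappa^2$ near any point where it attains this minimum value. The claim follows.

The components of $\Gamma_1$ are therefore intersections of hyperplanes with $\HH$, and the same argument applies to $F_2'$. So if $(X,Y)$ is an extremal pair, then
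$$P_1 := (X + N_0^\perp)\cap\HH \subset F_1', \qquad P_2 := (Y + N_2^\perp)\cap\HH \subset F_2',$$
and both sets consist of regular points. For $z \in \partial\HH$ we have
$$d^2(z-X)\cdot N_0 = |z-X|^2 - |z-Y|^2 = -d^2(z-Y)\cdot N_2.$$
Since $x \neq y$, the sets $P_1$ and $P_2$ are half-hyperplanes with the common edge
$$\ell = \{z \in \partial\HH : |z-X| = |z-Y|\}.$$

We can arrange that $0 \in \ell$. Let $(X_r,Y_r)$ be the pairs from Lemma \ref{Trapping}. They satisfy $|X_r| + |Y_r| \leq Cr$, and by Lemma \ref{Tilt} also $|x_r - y_r| \geq cr$. So their edges contain points $z_r$ with $|z_r| \leq Cr$. Dilating $(X_r,Y_r)$ by the factor $1/r$ about $z_r$ gives new extremal pairs, which stay in a compact subset of $\HH\times\HH$. Any limit as $r \to 0$ is an extremal pair $(X,Y)$ with $|X| = |Y|$.

For this pair $\ell = \{z\cdot(x-y) = 0\}$. From $X\cdot N_0 = 0$ we get
$$2x\cdot(x-y) = sd^2\,N_0\cdot e \geq 0.$$
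If $N_0\cdot e > 0$, then $P_1$ projects onto the half-space $\{z\cdot(x-y) > 0\}$. If $N_0\cdot e = 0$, then $P_1$ is vertical and contains $e$, and the outer normal of $F_1'$ along $P_1$ points in the direction $y-x$. In both cases $\proj F_1'$ contains $B_\delta \cap \{z\cdot(x-y) > 0\}$ for some $\delta > 0$. By symmetry, $\proj F_2'$ contains the other half of a small ball.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
We begin with (a), by a counting argument in the spirit of \cite{LW}. Let $u_1,\dots,u_N$ be solutions with disjoint positivity sets $\Omega_i$, and let $P = m_1\cdots m_N$. For each $R$, at least half of the sets satisfy $|\Omega_i \cap B_R| \leq 2|B_R|/N$. We apply (\ref{Thin}) to these and (\ref{Trivial}) to the others. If $N > C(n,\lambda)$, we get $P(2R) \geq 2P(R)$ for all $R$. This is impossible, since $P$ is bounded and is positive for large $R$.

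Suppose now that (b) fails. Then there are triples $(u_1^j,u_2^j,u_3^j)$ of solutions with disjoint positivity sets, whose integrands tend to $1$ in $C^2(\mathbb{S}^n)$. Let $P_j = m_1^jm_2^jm_3^j$. In the rest of the proof $R$ ranges over $\{1,2,4,\dots\}$. We call such a sequence of triples \emph{balanced} if
$$P_j(1) > 0 \quad \text{and} \quad P_j(R) \leq R^{\epsilon_j}P_j(1) \text{ for all } R, \quad \text{where } \epsilon_j \to 0.$$
Since $P_j$ is bounded, we obtain a balanced sequence by rescaling by a radius that maximizes $R^{-1/j}P_j(R)$.

By (\ref{Trivial}), after passing to a subsequence the limits $M_i(R) = \lim_j m_i^j(R)/m_i^j(1)$ exist and satisfy
\begin{equation}\label{Bounds}
M_1M_2M_3 \leq 1, \qquad R^{-n-2} \leq M_i(R) \leq R^{2n+4}.
\end{equation}
We may also assume that each $m_i^j(1)$ converges. We call the index $i$ \emph{steep} if the limit is positive, and \emph{shallow} if it is zero.

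For steep $i$, Lemma \ref{Compact} gives a limit phase $F_i$. It is nonempty, because
\begin{equation}\label{Volume}
\lim_j m_i^j(R) = R^{-n-2}\int_{F_i \cap (B_R \times (0,R))} 2s \leq R^{-n}|B_R \cap \proj F_i|.
\end{equation}
For shallow $i$, Lemma \ref{Small} gives a nonzero subharmonic limit $w_i$. We write $J_i$ and $\mu_i$ for the corresponding quantities in (\ref{ACF}), so that
\begin{equation}\label{JM}
(R/2)^{-2}J_i(R/2) \leq CM_i(R).
\end{equation}
The sets $\proj F_i$ and $\{w_i > 0\}$ belonging to the three indices have positive measure and are pairwise disjoint up to null sets. In particular each $w_i$ is nonconstant, so $J_i(r) > 0$ for large $r$. We distinguish three cases:
\begin{enumerate}[(A)]
\item at least two indices are steep;
\item no index is steep;
\item exactly one index is steep.
\end{enumerate}

In case (A), say that $1$ and $2$ are steep, and let $G = \proj(F_1 \cup F_2)$. By (\ref{Shadow}), $\limsup_j|\Omega_3^j \cap B_R| \leq |B_R \setminus G|$. So (\ref{Thin}) gives
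$$M_3(R) \leq C\left(R^{-n}|B_R \setminus G|\right)^{1/n}M_3(2R).$$
By (\ref{Bounds}), $R^{-2n-5}M_3(R)$ is positive and tends to zero. Hence there are $R_k \to \infty$ such that
$$M_3(R) \geq (R/R_k)^{2n+5}M_3(R_k) \quad \text{for } R \leq R_k.$$
Apply Lemma \ref{Filling} to this sequence. We may take $\delta \leq 1/2$ to be a power of $2$. Using (\ref{Trivial}) in the last step, we find that along a subsequence
$$\delta^{2n+5}M_3(R_k) \leq M_3(\delta R_k) \leq o(1)M_3(2\delta R_k) \leq o(1)(2\delta)^{-n-2}M_3(R_k).$$
This is a contradiction.

In case (B) we have $\mu_1+\mu_2+\mu_3 \leq 1$ almost everywhere. By (\ref{ACF}), $r^{-6}J_1J_2J_3$ grows at least like $r^2$. This contradicts (\ref{Bounds}) and (\ref{JM}).

In case (C), say that $1$ is steep. Suppose first that $M_1(R_k) \geq c > 0$ for some $R_k \to \infty$. Let $\mu_1(r)$ be the fraction of $\partial B_r$ covered by $\proj F_1$. By (\ref{Volume}), $|B_{R_k} \cap \proj F_1| \geq c'R_k^n$, and so $\int_1^\infty \mu_1(r)\,dr/r = \infty$. By (\ref{ACF}),
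$$r\frac{d}{dr}\log\frac{J_2J_3}{r^4} \geq 4 - 4(\mu_2+\mu_3) \geq 4\mu_1.$$
Thus $r^{-4}J_2J_3 \to \infty$. But by (\ref{JM}) and (\ref{Bounds}), its value at $r = R_k/2$ is at most $C/M_1(R_k) \leq C/c$, a contradiction.

It remains to treat case (C) when $M_1(R) \to 0$, and we reduce this to case (B). Fix $k$, and choose a dyadic radius $R_0$ such that $M_1(R) < 1/k$ for $R \geq R_0$. Let $R_j'$ maximize $R^{-1/k}P_j(R)$ over $R \geq R_0$. For large $j$ we have
$$P_j(R_0) \geq R_0^{-3(n+2)}P_j(1), \qquad R^{-1/k}P_j(R) \leq R^{-1/(2k)}P_j(1).$$
So $R_j'$ is bounded independently of $j$. Therefore, for some $j = j(k) \geq k$, we have $m_i^j(R_j') \leq C/k$ for $i = 1,2,3$. Rescaling these triples by $R_{j(k)}'$ gives a balanced sequence in which all three indices are shallow. This was excluded in case (B), and the proof is complete.
\end{proof}

\section{Examples}\label{Ex}

We first construct $N$ disjoint planar domains that carry solutions of $N$ different constant-coefficient equations. Most of the time each domain is a thin sector, which its own equation sees as almost a half-plane. The domains take turns at being wider than a half-plane, and the gain during one turn pays for the losses during the others.

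\begin{lem}\label{Linear}
For $N \geq 3$ there are disjoint nonempty open sets $\Omega_1,\dots,\Omega_N \subset \R^2$, positive definite matrices $A_j$, and functions $w_j \in C^\infty(\Omega_j) \cap C(\overline{\Omega_j})$ such that $w_j = 0$ on $\partial\Omega_j$ and
$$w_j > 0, \qquad \tr(A_jD^2w_j) = 0, \qquad C^{-1} \leq |\nabla w_j| \leq C \qquad \text{in } \Omega_j.$$
\end{lem}
\begin{proof}
Use the coordinates $z = \exp(\tau + i\theta)$, and let $L>1$ be large. Let $H$ be the continuous function that equals $l$ on $[lNL,\,(l+1)NL-1]$ for each $l \in \mathbb{Z}$, and is linear on the remaining intervals. Define
$$\beta_j(\tau) = \left(j+\tfrac12\right)\frac{\pi}{N} - \pi H(\tau - jL), \qquad D_j = \{\beta_{j-1}(\tau) < \theta < \beta_j(\tau)\}.$$
We have $\pi/N \leq \beta_j - \beta_{j-1} \leq \pi + \pi/N$ and $\beta_N = \beta_0 + 2\pi$. So $D_1,\dots,D_N$ are disjoint and simply connected. Each is invariant under the map
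$$\sigma(z) = -\Lambda z, \qquad \Lambda = \exp(NL).$$

Let $K_j$ be the sector $\{|\theta - j\pi/N| < \pi/(2N)\}$. One period of $D_j$ consists of the following pieces:
\begin{itemize}
\item for $\tau \in [(j-1)L,\,jL-1]$, the sector obtained by enlarging $K_j$ by an adjacent half-plane;
\item for $\tau \in [jL,\,(j-1+N)L-1]$, the sector $K_j$;
\item two transitions, each over a $\tau$-interval of length one.
\end{itemize}
Let $T_j$ be the linear map that contracts the axis of $K_j$ by a factor $\epsilon$ and fixes the orthogonal direction. Then $T_jK_j$ has an opening $\omega$ that tends to $\pi$ as $\epsilon \to 0$, and the image of the enlarged sector has opening $\pi + \omega$. Fix $\epsilon$ so small that
\begin{equation}\label{Average}
\frac{N-1}{\omega} + \frac{1}{\pi+\omega} < \frac{N}{\pi}.
\end{equation}

The map $\sigma$ commutes with $T_j$, and $(T_jD_j)/\sigma$ is an annulus with Lipschitz boundary. It is conformally equivalent to a flat cylinder. That is, there is a conformal map $g$ from $T_jD_j$ onto $\{|\operatorname{Im} g| < \pi/2\}$ with $g\circ\sigma = g + p$ for some $p > 0$. By Dirichlet's principle, $p/\pi$ is the least Dirichlet energy of a function on the annulus that equals $0$ on one boundary curve and $1$ on the other.

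As a competitor, take the function that is affine in the argument of $T_jz$ on each arc $D_j\cap\{|z| = \text{const}\}$. On the two sector pieces its energy is the length of the $\tau$-interval divided by the opening of the image sector. On the transitions its energy is bounded independently of $L$. By (\ref{Average}), for large $L$ we get
$$\frac{p}{\pi} \leq \frac{(N-1)L}{\omega} + \frac{L}{\pi+\omega} + C < \frac{NL}{\pi}.$$
Thus $a := p/\log\Lambda < 1$.

Let $U = \{|\operatorname{Im} g| < a\pi/2\}$ and $w = \operatorname{Re}\exp(g/a)$. Then $w$ is positive and harmonic in $U$, and $w\circ\sigma = \Lambda w$. Since $a < 1$, the set $U/\sigma$ is compactly contained in $(T_jD_j)/\sigma$. The function $|\nabla w| = |g'\exp(g/a)|/a$ is $\sigma$-invariant and does not vanish, so it lies between two positive constants in $U$. Moreover $w$ vanishes on $\partial U \setminus \{0\}$, and $w \leq C|z|$. We take $\Omega_j = T_j^{-1}U$, $w_j = w\circ T_j$ and $A_j = T_j^{-2}$.
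\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{examples}}]
Extend $\Omega_j$ and $w_j$ trivially in the remaining $n-2$ variables, and extend $A_j$ by the identity. Choose a smooth path $A(\tau)$, $\tau \in \R$, in the convex hull of $I, A_1,\dots,A_N$, with the following properties:
\begin{itemize}
\item $A(\tau) = I$ for $\tau \geq 0$ and for very negative $\tau$;
\item $A(\tau) = A_j$ on an interval $I_j \subset (-\infty,0)$ of length greater than $2\log C + 1$, with $C$ as in Lemma \ref{Linear};
\item $|A'| + |A''|$ is small.
\end{itemize}
The function $q(p) = \frac12\,p\cdot A(\log|p|)p$ is smooth and even, and $D^2q = A + O(|A'| + |A''|)$ is uniformly positive and bounded. We have $q = |p|^2/2$ outside $B_1$, and $D^2q = A_j$ where $\log|p|$ is in the interior of $I_j$.

Let $\chi$ be a smooth radial function that vanishes on $B_1$ and equals one outside $B_2$. For small $\delta > 0$ set
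$$\phi_\delta(p) = 1 + \delta^2q(p/\delta) + \chi(p/\delta)\left(\sqrt{1+|p|^2} - 1 - |p|^2/2\right).$$
Then $\phi_\delta = \sqrt{1+|p|^2}$ outside $B_{2\delta}$. We have $D^2\phi_\delta = D^2q(\cdot/\delta)$ in $B_\delta$, and $D^2\phi_\delta = I + O(\delta^2)$ in $B_{2\delta}\setminus B_\delta$. It follows that
$$\Phi_\delta(z,z_{n+1}) = |z_{n+1}|\,\phi_\delta(z/z_{n+1})$$
extends to a smooth even integrand whose ellipticity constant is independent of $\delta$. On $\mathbb{S}^n$, the difference $\Phi_\delta - 1$ is $O(\delta)$ in $C^1$ and bounded in $C^2$. So it tends to zero in $C^{1,\alpha}$ for every $\alpha < 1$.

Finally, choose constants $c_j > 0$ such that $\log|c_j\nabla w_j|$ takes values in the interior of $I_j$, and let $u_j = \delta c_jw_j$. In $\Omega_j$ we have
$$\tr\left(D^2\phi_\delta(\nabla u_j)D^2u_j\right) = \tr(A_jD^2u_j) = 0.$$
Thus each of $\Omega_1,\dots,\Omega_N$ supports a Lipschitz graph for $\Phi_\delta$.
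\end{proof}

\begin{rem}
The constant $\eta$ in Theorem \ref{main} comes from a compactness argument and is not explicit. The proof allows each of the three graphs to have its own integrand within $\eta$ of area. We do not determine $N(\Phi)$ for a given integrand far from area.
\end{rem}

\end{document}
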